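\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fe}{\mathfrak{e}}

\begin{document}
\title[The Meissner effect for lattice Fermi systems]
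{The Meissner Effect for Lattice Fermi Systems\\ with Finite--Range Pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider electrons on $\mathbb{Z}^3$ with a general finite--range
interaction that conserves charge and one spin component, together with a BCS
interaction of finite range $\ell$. They are minimally coupled to a classical
magnetic field in thermal equilibrium. We prove that, for large but fixed
$\ell$, the thermodynamic game of Bru and de Siqueira Pedra decides whether the
system expels an applied field. If the game has a non--degenerate circle of
non--zero solutions then, below a positive critical field, the mean induction is
exponentially small in $\ell$, uniformly in the volume. For on--site pairs and
narrow bands it is exactly zero in the thermodynamic limit, and the pressure is
not analytic in the field. If zero solves the game then the field penetrates.
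The proof needs neither reflection positivity nor the absence of a sign problem,
and the general theorem covers $d$--wave pairing and Hubbard repulsions of any
strength.
\end{abstract}
\maketitle

\section*{Preface}

The equilibrium property that defines a superconductor is the Meissner effect:
as long as the applied field $h$ is below a critical value, the magnetic
induction in the bulk vanishes. In thermodynamic terms, the pressure does not
depend on $h$ in an interval around $0$. A derivation from a many--electron
Hamiltonian has to treat the induction as a degree of freedom. It must then show
that flux lines have a positive tension in spite of all thermal and quantum
fluctuations.

For pairing forces of infinite range, and without a dynamical field, Bru and de
Siqueira Pedra \cite{BP} determined the equilibrium states for an arbitrary
short--range part of the Hamiltonian. The answer is given by a thermodynamic
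game. For a BCS attraction this game is the minimization of a function $\ff(c)$
of a complex order parameter, and the model is called superconducting if the
minimizers are non--zero. With Rodrigues Alves they showed that such models are
limits of models whose pairing force has a range $\ell\to\infty$ \cite{BPA}. As
noted there, this convergence does not imply a phase transition at any finite
$\ell$.

We prove here that the criterion given by the game is a criterion for the
Meissner effect at \emph{finite} range. Suppose that $\ff$ has a non--degenerate
circle of minimizers and that $\ell$ is large. Then there is $h_0>0$,
independent of $\ell$ and of the volume, such that for $|h|\le h_0$:
\begin{itemize}
\item For every short--range part, the mean induction is at most
$\e^{-\eta\ell}$ in all large volumes. In samples up to a size exponential in
$\ell$, with overwhelming probability no flux enters at all.
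\item For on--site pairs and narrow bands, no flux enters in the thermodynamic
limit. The pressure is then constant on $[-h_0,h_0]$, so that the system has a
positive lower critical field.
\end{itemize}
If instead $0$ minimizes $\ff$, the induction is close to its vacuum value. For
wide bands we do \emph{not} prove that the induction is exactly zero in infinite
volume; Section \ref{concluding} identifies the missing estimate.

The proof is a Peierls argument for vortex lines. A weak measurement of the pair
field first attaches a classical Ginzburg--Landau configuration to the quantum
Gibbs state. Probabilities of events are bounded by ratios of partition
functions, with errors proportional to the size of the region concerned and not
to the volume. Vortex lines are then removed together with their flux. Since a
vortex carries half the flux quantum of an electron, its removal is invisible to
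distant pairs but not to single electrons. The last step bounds this non--local
effect.

Part \ref{partI} contains the model, the main results (Theorems \ref{main} and
\ref{normal}), examples and a discussion of earlier work. The proofs form Part
\ref{partII}.

\part{Main Results and Discussions}\label{partI}

\section{Fermi Systems in a Dynamical Magnetic Field}

\subsection{Local interactions and the thermodynamic game}

Let $\mathcal{U}$ be the CAR algebra generated by $a_{x,\uparrow}$ and
$a_{x,\downarrow}$, $x\in\mathbb{Z}^3$. We write $\alpha_x$ for the
translations, $E_1$ for the set of translation invariant states and $s(\rho)$
for the entropy density. All lattice distances refer to the maximum norm.

Fix $r\in\mathbb{N}$ and two elements $\fe=\fe^*$ and $b$ of $\mathcal{U}$,
supported in $\Lambda_r:=\{|x|\le r\}$, with $\|b\|\le1$. They are the energy
per site, chemical potential included, and the pair field. We assume that the
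transformations
\begin{equation}\label{charges}
a_{x,\uparrow}\mapsto \e^{i\varphi}a_{x,\uparrow},\qquad
a_{x,\downarrow}\mapsto \e^{i\varphi'}a_{x,\downarrow}
\end{equation}
leave $\fe$ invariant and multiply $b$ by $\e^{i(\varphi+\varphi')}$. In
particular both are even. Fix also $\beta\in(0,\infty)$ and $g>0$.

\begin{definition}[Approximating free--energy density]
Let $f(\rho):=\rho(\fe)-\beta^{-1}s(\rho)$ and, for $c\in\mathbb{C}$,
\[
P(c):=-\min_{\rho\in E_1}\big\{f(\rho)-2g\re(\bar c\,\rho(b))\big\},\qquad
\ff(c):=g|c|^2-P(c).
\]
\end{definition}

The function $\ff$ depends only on $|c|$. Its minimizers are the conservative
strategies of the thermodynamic game. We use the following results of
\cite[Theorems 1.16, 2.12, 2.36 and Proposition 7.4]{BP}, where $\Delta$ runs
through growing cubes.
\begin{itemize}
\item[(F1)] The pressure of $\sum_{x\in\Delta}\alpha_x(\fe-g\bar cb-gcb^*)$
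converges to $P(c)$.
\item[(F2)] The pressure of $\sum_{x\in\Delta}\alpha_x(\fe)
-g|\Delta|^{-1}\sum_{x,y\in\Delta}\alpha_x(b)^*\alpha_y(b)$ converges to
$-\min\ff$.
\item[(F3)] If $c$ minimizes $\ff$ then there is an ergodic state
$\rho_c\in E_1$ with $\rho_c(b)=c$ and $f(\rho_c)=\ff(c)+g|c|^2$. In an ergodic
state the variance of every space average tends to zero.
\end{itemize}
These statements are not affected by surface terms.

\begin{hypothesis}[Superconducting regime of the game]\label{SC}
There are $m,c_0>0$ such that $\ff(c)\ge\min\ff+c_0(|c|-m)^2$ for all
$c\in\mathbb{C}$.
\end{hypothesis}

This holds for almost every $g$ for which $0$ is not a minimizer, see
Proposition \ref{generic}.

\subsection{Magnetic fields}

Let $\ell>r$ be an integer and $n\ge16$ a power of two. The electrons live on
$\Lambda:=(\mathbb{Z}/n\ell\mathbb{Z})^3$ and the field on
$\T:=(\mathbb{Z}/n\mathbb{Z})^3$. We place the site $x$ at the point $x/\ell$ of
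the torus $(\mathbb{R}/n\mathbb{Z})^3$ and set
$[x]:=\lfloor x/\ell\rfloor\in\T$. The \emph{cube} $u\in\T$ is the set of sites
with $[x]=u$. Links and plaquettes of $\T$ are \emph{based} at their lowest
corner, and $\dd$ is the coboundary operator.

\begin{definition}[Magnetic fields]
A \emph{pair} $(U,B)$ consists of a $U(1)$--valued $1$--cochain $U$ and a real
$2$--cochain $B$ on $\T$ with $\dd B=0$. It is a \emph{magnetic field} if
$\dd U=\e^{iB}$. The magnetic fields form a locally compact abelian group
$\mathfrak{F}$, with Haar measure $\mu$.
\end{definition}

The flux of a magnetic field through a cross--section of $\T$ normal to the
$i$--th axis is $2\pi N_i$ with $N_i\in\mathbb{Z}$. The \emph{mean induction}
along the third axis is
\[
\bar B:=n^{-3}\sum_{p\ \mathrm{horizontal}}B_p=2\pi N_3/n^2 .
\]

Any pair defines a divergence--free vector field on the continuous torus. In
each unit cube, its $i$--th component interpolates linearly between the values
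of $B$ on the two faces normal to the $i$--th axis. For $|u-v|\le1$ fix a
shortest lattice path $\pi_{uv}$ from $u$ to $v$, with $\pi_{vu}$ its reverse.
For sites with $|[x]-[y]|\le1$, join $[x]$, $x/\ell$, $y/\ell$, $[y]$ by
segments, return along $\pi_{[y][x]}$, and let $\vartheta_{xy}$ be the flux
through this closed curve. Put
\[
W_{xy}:=U(\pi_{[x][y]})\,\e^{i\vartheta_{xy}}=\overline{W_{yx}},
\]
where $U(\pi)$ is the product of $U$ along $\pi$. For a magnetic field, $W_{xy}$
is the usual Peierls phase along the segment from $x$ to $y$, written in a
convenient gauge.

The phase $W_{xy}$ depends only on links and plaquettes based within distance
$2$ of $[x]$. Let $|B|_u$ be the maximum of $|B_p|$ over the plaquettes based
within distance $2$ of $u$. Then $\vartheta_{xx}=0$ and, if $[x']=[x]$ and
$[y']=[y]$,
\begin{equation}\label{theta}
|\vartheta_{xy}|\le C|B|_{[x]},\qquad
|\vartheta_{xy}-\vartheta_{x'y'}|\le C|B|_{[x]}\,\frac{|x-x'|+|y-y'|}{\ell}.
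\end{equation}

\subsection{Internal energies and Gibbs states}

Let $J\ge0$ be a continuous even function on $\mathbb{R}^3$, supported in
$[-1,1]^3$, with $J(0)>0$ and $\int J=g$. For $O$ supported in $\Lambda_r$, let
$O_x$ be obtained from $\alpha_x(O)$ by the substitution
$a_{y,\mathrm{s}}\mapsto W_{xy}a_{y,\mathrm{s}}$.

\begin{definition}[Internal energy with finite--range pairing]
For any pair $(U,B)$,
\[
H(U,B):=\sum_{x\in\Lambda}\fe_x-\frac1{\ell^3}\sum_{x,y\in\Lambda}
J\Big(\frac{x-y}{\ell}\Big)W_{xy}^2\,b_x^*b_y,\qquad
Z(U,B):=\Tr\e^{-\beta H(U,B)}.
\]
\end{definition}

For $U=1$ and $B=0$ this is a translation invariant BCS model of Kac type, as in
\cite{BPA}. Now fix a vacuum permeability $\kappa>0$.

\begin{definition}[Gibbs state in an applied field]
For $h\in\mathbb{R}$ let
\[
M_h(B):=\frac1{2\kappa}\sum_pB_p^2-hn^3\bar B,\qquad
\dd\PP_h:=\mathcal{Z}_h^{-1}\,\e^{-\beta\ell^3M_h(B)}Z(U,B)\,\dd\mu ,
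\]
where $\mathcal{Z}_h$ normalizes $\PP_h$. In the Gibbs state $\omega_h$ the
field has law $\PP_h$ and, given the field, the electrons are in the Gibbs state
of $H(U,B)$. The pressure is $p_n(h):=(\beta\ell^3n^3)^{-1}\ln\mathcal{Z}_h$.
\end{definition}

\begin{remark}[Physical content of the model]
The field is classical and static, with an ultraviolet cutoff at the length
$\ell$. There is no long--range Coulomb force. The Maxwell energy is scaled so
that the penetration depth is of order $\ell$, like the coherence length; their
ratio is tuned by the arbitrary constant $\kappa$. Without electrons,
$\bar B\to\kappa h$ as $n\to\infty$.
\end{remark}

\section{The Meissner Effect}

\subsection{Flux expulsion and flux penetration}

The \emph{parity} of a site $y$ is $(-1)^{n_y}$, with $n_y$ the number of
electrons at $y$.

\begin{definition}[Narrow bands]\label{narrow}
The model has \emph{narrow bands} if $b$ commutes with all site parities and
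$\fe=\fe'+\fe''$, where $\fe'$ commutes with all site parities and
$\beta\|\fe''\|\le t_r$. Here $\fe',\fe''$ are self--adjoint and supported in
$\Lambda_r$, and $t_r>0$ is a constant depending only on $r$, fixed in Lemma
\ref{perimeter}.
\end{definition}

\begin{theorem}[Meissner effect]\label{main}
Under Hypothesis \ref{SC} there are $h_0,\eta>0$ and $\ell_0,n_0\in\mathbb{N}$
such that, for all $\ell\ge\ell_0$, $n\ge n_0$ and $|h|\le h_0$, the bound
\begin{equation}\label{mainbound}
\PP_h\big(|\bar B|\ge y\big)\le\exp\big(-\eta\,\ell^3n^3y\big)
\end{equation}
holds

\emph{(i)} for all $y\ge\e^{-\eta\ell}$, without further assumptions;

\emph{(ii)} for all $y>0$, if the model has narrow bands.
\end{theorem}

\begin{corollary}[Perfect diamagnetism]\label{perfect}
Take the parameters as in Theorem \ref{main}.

\emph{(i)} If the model has narrow bands, or if $n^2\le\e^{\eta\ell}$, then
\[
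\PP_h(\bar B\ne0)\le\e^{-\eta\ell^3n}\qquad\text{and}\qquad
\|\omega_h-\omega_0\|\le4\,\e^{-\eta\ell^3n}.
\]

\emph{(ii)} For narrow bands and fixed $\ell\ge\ell_0$, every limit point of the
functions $p_n(\cdot)-p_n(0)$ as $n\to\infty$ vanishes on $[-h_0,h_0]$ and is
positive for large $|h|$. In particular it is not real analytic.
\end{corollary}

Thus no observable of the electrons or of the field responds to a weak applied
field. The opposite happens when the game predicts no order.

\begin{theorem}[Normal phase]\label{normal}
Assume that $\ff(0)=\min\ff$. For all $h\in\mathbb{R}$ and $y>0$ there is
$\eta>0$ such that, for all large $\ell$ and $n$,
\[
\PP_h\big(|\bar B-\kappa h|\ge y\big)\le\exp(-\eta\,\ell^3n^3).
\]
\end{theorem}

Together the two theorems cover almost all couplings:

\begin{proposition}[Genericity of Hypothesis \ref{SC}]\label{generic}
Fix $\fe$, $b$ and $\beta$. There is $g_{\mathrm c}\in[0,\infty]$ such that
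$\ff(0)=\min\ff$ for $g\le g_{\mathrm c}$, whereas Hypothesis \ref{SC} holds for
Lebesgue almost every $g>g_{\mathrm c}$. If $\rho(b)\neq0$ for some $\rho\in E_1$
then $g_{\mathrm c}<\infty$.
\end{proposition}

\subsection{Examples of applications}

\subsubsection*{The BCS model}
Let $\fe$ be a hopping term with even dispersion $\epsilon(k)$, and let
$b=\sum_y\phi(y)a_{y,\downarrow}a_{0,\uparrow}$ with $\phi\ne0$ real and even.
This includes $s$--wave and $d$--wave pairing. Up to a constant,
\[
P(c)=\frac2\beta\int\ln\cosh\Big(\frac\beta2
\sqrt{\epsilon(k)^2+g^2|c|^2\hat\phi(k)^2}\Big)\frac{\dd k}{(2\pi)^3}.
\]
Hence $\ff$ has a positive second derivative with respect to $|c|^2$, and
Hypothesis \ref{SC} holds exactly when
\[
g\int\hat\phi(k)^2\,\frac{\tanh(\beta\epsilon(k)/2)}{2\epsilon(k)}\,
\frac{\dd k}{(2\pi)^3}>1 .
\]
So Theorem \ref{main} (i) applies at every temperature below the BCS critical
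temperature, and Theorem \ref{normal} at all other positive temperatures. The
coupling may be arbitrarily weak.

\subsubsection*{Correlated electrons}
The element $\fe$ may contain Hubbard, density--density, exchange and Zeeman
terms of any sign and strength. The approximating interaction then need not be
solvable, nor have a unique equilibrium state. All these terms commute with the
site parities. For $b=a_{0,\downarrow}a_{0,\uparrow}$, Definition \ref{narrow}
therefore restricts only the one--electron hopping.

\subsection{Concluding remarks}\label{concluding}

\subsubsection*{Previous results}
Bardeen, Cooper and Schrieffer \cite{BCS} obtained the Meissner effect in linear
response within their mean--field theory. Sewell \cite{Sewell} derived it from
the assumption of off--diagonal long--range order. Bru and de Siqueira Pedra
\cite{BPM} gave a thermodynamic analysis with a self--generated field for the
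strong coupling BCS--Hubbard model, whose pairing force has infinite range.
Ginzburg--Landau theory has been derived from the BCS functional \cite{FHSS},
and its lower critical field is well understood \cite{SS}. These last results
concern minimizers of effective functionals, not Gibbs states of many electrons.

For finite--range pairing, Koma \cite{Koma} proved long--range order by
reflection positivity in a $\pi$--flux model with weak hopping and no dynamical
field. Superconducting phases with a dynamical gauge field are known for
classical lattice Higgs models \cite{BBIJ,KK}. We know of no earlier proof of
flux expulsion, uniformly in the volume, for a finite--range Hamiltonian of
interacting electrons coupled to their own field.

\subsubsection*{Origin of the methods}
The contour argument is modeled on the theory of classical Kac potentials
\cite{CP,BZ,Presutti}. The replacement of block operators by numbers is a local
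form of the approximating Hamiltonian method, see \cite[Section 10.2]{BP}. The
commutator estimate in Lemma \ref{holder} is the standard one of
\cite[Theorem 6.2.4]{BR}. Lemma \ref{square} uses the two opposite rotations of
Pfister's proof of the Mermin--Wagner theorem \cite{Pfister}, and Lemma
\ref{dyadic} is a discrete Federer--Fleming deformation \cite{FF}.

\subsubsection*{What remains open}
Narrow bands are used only in Lemma \ref{perimeter}. It says that thin lines of
flux $\pi$ change the free energy by at most a constant times their length. The
same estimate for wide bands would give Theorem \ref{main} (ii) in general. It
is plausible in view of the exponential decay of one--fermion correlations at
positive temperature \cite{Hastings}, but we have only proved it up to
logarithms (Lemma \ref{dyadic}).

\part{Proofs and Complementary Results}\label{partII}

\section{Classical Description of the Pair Field}\label{classical}

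\begin{notation}[Constants]
Constants $C$ may change from line to line. They depend only on
$\fe,b,r,J,\beta,\kappa$ and the constants of Hypothesis \ref{SC}. A dependence
on the auxiliary parameters $q\in\mathbb{N}$, $\lambda>1$ and $\theta\in(0,1)$
introduced below is shown by a subscript. The range $\ell$ is always chosen
last.
\end{notation}

Cut each cube into $q^3$ boxes $\Delta_j$ with sides $\lfloor\ell/q\rfloor$ or
$\lceil\ell/q\rceil$. Put $v_j:=|\Delta_j|/\ell^3$ and pick $x_j\in\Delta_j$. We
write $j\in u$ if $\Delta_j$ lies in the cube $u$, and similarly $j\in G$ for
$G\subseteq\T$. With sums over the sites $x$ such that
$x+\Lambda_r\subseteq\Delta_j$, define
\[
H_j:=\sum_x\alpha_x(\fe),\qquad
\psi_j:=\frac1{|\Delta_j|}\sum_x\alpha_x(b)=:X_j+iY_j ,
\]
where $X_j,Y_j$ are self--adjoint. These operators do not depend on the field,
and they commute for different boxes. Set
\[
Q_j(z):=(X_j-\re z)^2+(Y_j-\im z)^2,\qquad
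J_{jk}:=J\Big(\frac{x_j-x_k}\ell\Big),\qquad w_{jk}:=W_{x_jx_k}^2 .
\]
By continuity of $J$, the numbers $g_j:=\sum_kv_kJ_{jk}$ are uniformly close to
$g$ for large $q$.

\subsection{Measurement of the order parameter}

With $\gamma_j:=\theta\beta\lambda|\Delta_j|$, the positive operators
\[
F_j(z):=\frac{\gamma_j}\pi\,\e^{-\gamma_j(X_j-\re z)^2/2}\,
\e^{-\gamma_j(Y_j-\im z)^2}\,\e^{-\gamma_j(X_j-\re z)^2/2}
\]
integrate over $z\in\mathbb{C}$ to the identity. Their product over $j$, in the
Gibbs state of $H(U,B)$, defines random outcomes $z=(z_j)$. We replace every
outcome outside the square $[-3,3]^2$ by $0$, and again write $\PP_h$ for the
joint law of $(U,B,z)$.

Since $\|X_j\|,\|Y_j\|\le1$, the integral of $F_j$ outside the square is at most
$2\e^{-4\gamma_j}$, whereas $F_j(0)\ge\pi^{-1}\gamma_j\e^{-2\gamma_j}$. So for
large $\ell$ the modified measurement is dominated by $F_j(z)\varpi(\dd z)$,
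where $\varpi$ is Lebesgue measure on the square plus a unit mass at $0$. Its
total mass is $37$. For $G\subseteq\T$ put
\[
K_z:=\lambda\sum_{j\in G}|\Delta_j|\,Q_j(z_j).
\]

\begin{lemma}[Probabilities and constrained partition functions]\label{holder}
Let $\theta$ be small, depending on $\lambda$, and let $\ell$ be large. If the
event $\mathcal{A}$ depends only on $(U,B)$ and $(z_j)_{j\in G}$ then
\[
\PP_h(\mathcal{A})\le\e^{(C_\lambda\theta^2\ell^3+C_q\ln\ell)|G|}
\Big(\frac1{\mathcal{Z}_h}\int_{\mathcal{A}}\e^{-\beta\ell^3M_h(B)}
\Tr\e^{-\beta(H(U,B)+K_z)}\,\dd\mu\prod_{j\in G}\varpi(\dd z_j)\Big)^{\theta}.
\]
\end{lemma}

\begin{proof}
Fix $(U,B)$ and $z$. Write $K=K_z=K_1+K_2$, where $K_1$ contains the $X_j$ and
$K_2$ the $Y_j$, and set
\[
R(s):=\e^{-sK_2}\e^{-sK_1}\e^{-sH}\e^{s(H+K)}.
\]
Then $R'(s)=R(s)L(s)$ with
\[
L(s):=\e^{-s(H+K)}\big(K-\e^{sH}K_1\e^{-sH}
-\e^{sH}\e^{sK_1}K_2\e^{-sK_1}\e^{-sH}\big)\e^{s(H+K)}.
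\]
Up to constants, $H$, $K_1$ and $K_2$ are sums of even terms, each supported on
at most $2|\Lambda_r|$ sites. The terms containing a given site have total norm
at most $C_\lambda$. An $N$--fold nested commutator of these operators with one
such term $O$ therefore has norm at most $C_\lambda^NN!\,\|O\|$. For small $s$,
up to three successive conjugations thus change $O$ by at most
$C_\lambda s\|O\|$. The terms of $K$ have total norm at most
$C_\lambda\ell^3|G|$, and $L(0)=0$. Hence $\|L(s)\|\le C_\lambda s\ell^3|G|$
and
\[
\|R(s)\|\le\exp(C_\lambda s^2\ell^3|G|).
\]

Take $s=\theta\beta/2$. H\"older's inequality for Schatten norms, with exponents
$2/\theta$ and $2/(1-\theta)$, gives
\[
\big\|\e^{-sK_2}\e^{-sK_1}\e^{-\beta H/2}\big\|_2^2
=\big\|R(s)\e^{-s(H+K)}\e^{-(1-\theta)\beta H/2}\big\|_2^2
\le\|R(s)\|^2\big(\Tr\e^{-\beta(H+K)}\big)^\theta Z^{1-\theta}.
\]
Given the field, the density of $(z_j)_{j\in G}$ with respect to $\prod\varpi$
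is therefore at most
\[
\Big(\prod_{j\in G}\frac{\gamma_j}\pi\Big)\|R(s)\|^2
\Big(\frac{\Tr\e^{-\beta(H+K)}}{Z(U,B)}\Big)^\theta .
\]
Integrate over $\mathcal{A}$ and apply Jensen's inequality to the concave
function $t\mapsto t^\theta$. The factors $\gamma_j/\pi$ and the mass of
$\prod\varpi$ contribute at most $\exp(C_q|G|\ln\ell)$.
\end{proof}

\subsection{Local Bogoliubov approximation}

Let $D\subseteq G$ be such that $G$ contains all vertices within distance $1$ of
$D$. Let $H^{\mathrm{out}}$ be the sum of those terms of $H(U,B)$ whose support
does not meet the cubes of $D$. Define
\[
\mathcal{K}_D(\psi):=\sum_{j\in D\text{ or }k\in D}
v_jv_kJ_{jk}w_{jk}\,\psi_j^*\psi_k,\qquad
\langle B\rangle_D:=\sum_{u:\ \dist(u,D)\le1}\big(1+|B|_u^2\big),
\]
and define $\mathcal{K}_D(z)$ in the same way.

\begin{lemma}[Substitution of numbers for operators]\label{substitution}
Let $\varepsilon>0$. For $\lambda$ and $q$ large, then $\ell$ large, the
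following holds for all pairs $(U,B)$ and all $z$ with entries in $[-3,3]^2$:

\emph{(i)} $\|H-H^{\mathrm{out}}-\sum_{j\in D}H_j+\ell^3\mathcal{K}_D(\psi)\|
\le\varepsilon\ell^3\langle B\rangle_D$.

\emph{(ii)} $\pm\ell^3(\mathcal{K}_D(\psi)-\mathcal{K}_D(z))
\le\frac12K_z+\varepsilon\ell^3|D|$.

\emph{(iii)} With the trace over the Fock space of $\Delta_j$,
\[
\ln\Tr\e^{-\beta(H_j+\lambda|\Delta_j|Q_j(z_j)/2)}
\le-\beta|\Delta_j|\big(\ff(z_j)+g|z_j|^2-\varepsilon\big).
\]
If $z_j$ minimizes $\ff$, the reverse inequality holds with $+\varepsilon$ in
place of $-\varepsilon$.
\end{lemma}

\begin{proof}
(i) Discard the terms of $H-H^{\mathrm{out}}$ in which some $\fe_x$ or $b_x$ is
not supported in a single box. Their total norm is at most $Cq\ell^2|D|$. In the
other terms, by \eqref{theta}, $\fe_x$ and $b_x$ differ from $\alpha_x(\fe)$ and
$\alpha_x(b)$ by at most $C|B|_{[x]}/\ell$. For $x\in\Delta_j$ and
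$y\in\Delta_k$ in neighboring or equal cubes,
$|W_{xy}^2-w_{jk}|\le C|B|_{[x]}/q$. Finally $J((x-y)/\ell)-J_{jk}$ is uniformly
small for large $q$.

(ii) With $\xi_j:=\psi_j-z_j$ we have
$\psi_j^*\psi_k-\bar z_jz_k=\xi_j^*\psi_k+\bar z_j\xi_k$ and
$\xi_j^*\xi_j\le2Q_j(z_j)$. For any operator $T$,
\[
\pm(T^*\xi_j+\xi_j^*T)\le\lambda^{-1/2}T^*T+\lambda^{1/2}\xi_j^*\xi_j .
\]
So the self--adjoint operator in (ii) is at most
$C\lambda^{-1/2}(\ell^3|D|+K_z)$.

(iii) Completing squares gives
$\lambda Q_j(z_j)/2\ge-g(\bar z_j\psi_j+z_j\psi_j^*)+2g|z_j|^2-C/\lambda$. The
upper bound follows from (F1), where the convergence is locally uniform in $c$
by equicontinuity. For the lower bound, use the restriction of $\rho_{z_j}$ from
(F3) in the Gibbs variational principle. By ergodicity,
$\rho_{z_j}(Q_j(z_j))\to0$ as $\ell\to\infty$. We only need this for minimizers
on one circle, where it is uniform by the symmetry \eqref{charges}.
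\end{proof}

From now on we assume Hypothesis \ref{SC}, until the proof of Theorem
\ref{normal}. Note that $m\le1$ by (F3).

\begin{definition}[Local Ginzburg--Landau energy]
For a pair $(U,B)$, outcomes $z$ and $u\in\T$,
\[
\E_u:=\frac1{2\kappa}\sum_{p\text{ based at }u}B_p^2
+\sum_{j\in u}v_j\Big(c_0(|z_j|-m)^2
+\frac12\sum_kv_kJ_{jk}|z_j-w_{jk}z_k|^2\Big).
\]
We put $\E(S):=\sum_{u\in S}\E_u$ and $\E_u^{(N)}:=\E(\{v:|v-u|\le N\})$.
\end{definition}

\begin{proposition}[Comparison of two configurations]\label{comparison}
Let $(U,B,z)$ and $(U',B',z')$ have the same $W_{xy}$ for $[x]\notin D$, the
same $B_p$ for $p$ not based in $D$, and the same $z_j$ for $j\notin D$. Assume
that $|z_j'|=m$ for $j\in D$. Let $\varepsilon>0$. For $\lambda$ and $q$ large,
then $\ell$ large,
\[
\frac1{\beta\ell^3}\ln
\frac{\e^{-\beta\ell^3M_0(B)}\Tr\e^{-\beta(H(U,B)+K_z)}}
{\e^{-\beta\ell^3M_0(B')}Z(U',B')}
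\le-\sum_u(\E_u-\E_u')
+\varepsilon\big(\langle B\rangle_D+\langle B'\rangle_D\big).
\]
\end{proposition}

\begin{proof}
The two configurations have the same $H^{\mathrm{out}}$. By Lemma
\ref{substitution} (i)--(ii), up to errors of the stated form,
\begin{align*}
H(U,B)+K_z&\ge H^{\mathrm{out}}+\sum_{j\in D}H_j+\tfrac12K_z
-\ell^3\mathcal{K}_D(z),\\
H(U',B')&\le H^{\mathrm{out}}+\sum_{j\in D}H_j+\tfrac12K_{z'}
-\ell^3\mathcal{K}_D'(z').
\end{align*}
The partition functions of the right--hand sides factorize over the boxes in $D$
and the complement of $D$. The last factor is the same for both and cancels. By
Lemma \ref{substitution} (iii) and Hypothesis \ref{SC}, the ratio of the other
factors contributes at most
\[
-\sum_{j\in D}v_j\big(c_0(|z_j|-m)^2+g|z_j|^2-g|z_j'|^2\big)
+\mathcal{K}_D(z)-\mathcal{K}_D'(z'),
\]
again up to such errors. Moreover,
\[
\mathcal{K}_D(z)=-\frac12\sum_{j\in D\text{ or }k\in D}
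v_jv_kJ_{jk}|z_j-w_{jk}z_k|^2+\sum_{j\in D}v_jg_j|z_j|^2
+\sum_{j\notin D,\ k\in D}v_jv_kJ_{jk}|z_j|^2 .
\]
The last sum is the same for $z'$. Since $g_j$ is close to $g$, adding the
Maxwell energies gives the claim.
\end{proof}

\section{Vortices and Their Removal}

\subsection{Vorticity}

Let $\zeta_u$ be a point of the circle $|c|=m$ closest to the average
$\sum_{j\in u}v_jz_j$, with $\zeta_u=m$ if this average is zero. Define a real
$1$--cochain $V$ with $|V|\le\pi$ by
\[
\bar\zeta_uU_{uv}^2\zeta_v=m^2\e^{iV_{uv}}.
\]
For a magnetic field, $\e^{i\dd V}=\e^{2iB}$. Hence
\begin{equation}\label{vorticity}
2B=\dd V+2\pi\nu ,
\end{equation}
where the \emph{vorticity} $\nu$ is an integer $2$--cochain with $\dd\nu=0$. Its
flux through the $i$--th cross--section is $2N_i$.

\begin{lemma}[Energy controls the phases]\label{phases}
For large $q$, every link $uv$ and every plaquette $p$ based at $u$,
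\[
\sum_{j\in u}v_j|z_j-\zeta_u|^2+V_{uv}^2\le C\E_u^{(3)},\qquad
|\nu_p|\le C\E_u^{(4)} .
\]
In particular there is $\delta>0$, independent of $q$, such that $\nu_p=0$
whenever $\E_v\le\delta$ for all $v$ with $|v-u|\le4$.
\end{lemma}

\begin{proof}
Let $\tilde z$ be the step function on the union $\Omega$ of the unit cubes $u$
and $v$ with values $z_j$ for $j\in u$ and $U_{uv}^2z_j$ for $j\in v$. As the
$z_j$ are bounded, \eqref{theta} gives
\[
|\tilde z_j-\tilde z_k|\le|z_j-w_{jk}z_k|+C(|B|_u+|B|_v).
\]
There is $r_0>0$ such that, for large $q$, $J_{jk}\ge J(0)/2$ whenever the two
boxes contain points of $\Omega$ at distance at most $r_0$. Chaining through a
fixed partition of $\Omega$ into cubes of side less than $r_0/2$ yields
\[
\iint_{\Omega^2}|\tilde z(x)-\tilde z(x')|^2
\le C\iint_{\Omega^2,\ |x-x'|\le r_0}|\tilde z(x)-\tilde z(x')|^2
\le C\E_u^{(3)} .
\]
Also $\int_\Omega(|\tilde z|-m)^2\le C\E_u^{(3)}$. So $\tilde z$ is within
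$C(\E_u^{(3)})^{1/2}$ in $L^2(\Omega)$ of both constants $\zeta_u$ and
$U_{uv}^2\zeta_v$. This is the first bound. With \eqref{vorticity} it gives
$\nu_p^2\le C\E_u^{(4)}$, and $|\nu_p|\le\nu_p^2$ because $\nu_p$ is an integer.
\end{proof}

\subsection{Contours}

For non--empty $S\subseteq\T$ define
\[
\partial S:=\{u:\dist(u,S)\le20,\ \dist(u,S^c)\le20\},\qquad
\hat S:=S\cup\partial S,
\]
\[
D:=\{u:\dist(u,S)\le3\},\qquad G:=\{u:\dist(u,S)\le21\}.
\]
Let $\nu^S$ be equal to $\nu$ on the plaquettes based in $S$ and to $0$
elsewhere. Let $V^S$ be $V$ rounded towards zero to a multiple of $1/q$ on the
links based in $S$, and $0$ elsewhere. We define a new configuration by
\begin{equation}\label{surgery}
U':=U\e^{-iV^S/2},\qquad B':=B-\tfrac12\dd V^S-\pi\nu^S,\qquad
z_j':=\begin{cases}\zeta_u,&j\in u\in D,\\ z_j,&j\notin D.\end{cases}
\end{equation}

\begin{lemma}[Removal of vortices]\label{removal}
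Assume that $\E_u\le\delta$ on $\partial S$. Then $\dd\nu^S=0$, the pair
$(U',B')$ satisfies
\begin{equation}\label{illegal}
\dd U'=(-1)^{\nu^S}\e^{iB'},
\end{equation}
and the assumptions of Proposition \ref{comparison} hold. Moreover, there are
constants $C_1,C_2$ with
\[
\E'(\hat S)\le C_1\E(\partial S)+Cq^{-2}|G|,\qquad
\pi\sum_p|\nu_p^S|\le C_2\E(\hat S).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{phases}, $\nu$ vanishes on the plaquettes based within distance
$16$ of both $S$ and $S^c$. Thus $\dd\nu^S=0$ and $\dd B'=0$. Equation
\eqref{illegal} is immediate. Only links and plaquettes based within distance
$1$ of $S$ are changed, so $W_{xy}$ is unchanged for $[x]\notin D$. The bound on
$\nu^S$ follows from Lemma \ref{phases}.

Put $V':=V-V^S$. Then $|V'|\le|V|$ everywhere, $|V'|\le1/q$ on links based in
$S$, and
\[
\bar\zeta_u(U_{uv}')^2\zeta_v=m^2\e^{iV_{uv}'},\qquad
2B'=\dd V'+2\pi(\nu-\nu^S).
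\]
For $j\in u$, $k\in v$ and $|u-v|\le1$ it follows from \eqref{theta} that
\[
|z_j'-w_{jk}'z_k'|\le|z_j'-\zeta_u|+|z_k'-\zeta_v|
+m\sum_{e\in\pi_{uv}}|V_e'|+C|B'|_u .
\]
If $\dist(u,S^c)>3$, these relations give $\E_u'\le Cq^{-2}$. If
$\dist(u,S)>4$ then $\E_u'=\E_u$. For all other $u$ the vorticity vanishes near
$u$, and Lemma \ref{phases} gives $\E_u'\le C\E_u^{(6)}$. This last sum involves
only vertices of $\partial S$. Summing over $\hat S$ concludes the proof.
\end{proof}

\begin{definition}[Contour event]
Given $\tau>0$, let $\mathcal{A}(S)$ be the event that
\begin{itemize}
\item[(a)] $\E_u\le\delta$ for all $u\in\partial S$;
\item[(b)] $8C_1\E(\partial S)\le\E(\hat S)$ and $\E(\hat S)\ge\tau|G|$;
\item[(c)] the flux of $\nu^S$ through the $i$--th cross--section is $2N_i$, for
$i=1,2,3$.
\end{itemize}
It depends only on $(U,B)$ and $(z_j)_{j\in G}$.
\end{definition}

On this event $B'$ has no net flux and, by Lemma \ref{removal},
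\begin{equation}\label{fluxbound}
n^3|\bar B|=\pi\Big|\sum_{p\ \mathrm{horizontal}}\nu_p^S\Big|
\le C_2\E(\hat S).
\end{equation}

\begin{lemma}[Flux forces a contour]\label{contour}
There are $\tau>0$ and $n_0$, independent of $q,\lambda,\theta,\ell$, with the
following property. For $n\ge n_0$ there is a family $\mathcal{S}$ of subsets of
$\T$, at most $\e^{CN}$ of which have $|G|=N$, such that
$\{\bar B\ne0\}\subseteq\bigcup_{S\in\mathcal{S}}\mathcal{A}(S)$.
\end{lemma}

\begin{proof}
Let $R\ge128$ be a power of two and tile $\T$ by blocks of side $R$. Two blocks
are adjacent if they touch. A block is \emph{bad} if its energy exceeds
$\delta$. A connected set of blocks is \emph{large} if it has at least $n/(8R)$
elements. Let $\Gamma$ be the union of the large connected components of the set
of bad blocks, and let $N$ be its number of blocks.

By Lemma \ref{phases}, $\nu$ lives within distance $4$ of the bad blocks. Its
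restriction to the neighborhood of one component is therefore closed. If the
component is not large and $n\ge n_0$, this restriction misses a cross--section
in each direction, so it has no flux. Thus all the flux of $\nu$ is carried near
$\Gamma$, and $\bar B\neq0$ implies $\Gamma\ne\emptyset$.

For $R/4\le i\le R/2$ put $S_i:=\{u:\dist(u,\Gamma)\le i\}$. Then (c) holds for
$S_i$. A vertex of $\partial S_i$ is at distance between $i-19$ and $i+20$ from
$\Gamma$. It lies in one of at most $26N$ blocks adjacent to $\Gamma$ but not in
$\Gamma$, and these are not bad. This gives (a), as well as
\[
\sum_i\E(\partial S_i)\le40\cdot26\,N\delta .
\]
On the other hand $\E(\hat S_i)\ge N\delta$ and $|G|\le27R^3N$. Hence (b) holds
for some $i$, provided that $R$ is a large enough constant and
$\tau:=\delta/(27R^3)$.

Let $\mathcal{S}$ consist of the sets $S_i$ obtained from all non--empty unions
of disjoint large connected sets of blocks. The number of connected sets with
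$N'\ge n/(8R)$ blocks is at most $(n/R)^3C^{N'}\le\e^{CN'}$. So there are at
most $\e^{CN}$ unions with $N$ blocks, and $N\le|G|$.
\end{proof}

\section{The Free Energy of Lines of Flux $\pi$}

By \eqref{illegal}, $(U',B')$ is in general not a magnetic field. To obtain one,
we must multiply $U'$ by a $\{\pm1\}$--valued $1$--cochain $\sigma$ with
$\dd\sigma=(-1)^{\nu^S}$. This multiplies $W_{xy}$ by
$\sigma_{xy}:=\sigma(\pi_{[x][y]})$ and leaves $W_{xy}^2$ unchanged.

We identify a link with the face common to its two cubes, and a plaquette with
the edge common to its four cubes. Then $\sigma$ is a set of faces, and the
plaquettes with $\dd\sigma=-1$ form its boundary modulo $2$. We write
$|\dd\sigma|$ for their number and put
\[
\mathrm{cost}(\sigma):=\sup_{(U,B)}\big|\ln Z(\sigma U,B)-\ln Z(U,B)\big|,
\]
the supremum being over all pairs. Clearly
$\mathrm{cost}(\sigma\sigma')\le\mathrm{cost}(\sigma)+\mathrm{cost}(\sigma')$.
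The obvious bound is proportional to the area of $\sigma$, which is too weak for
a Peierls argument.

\subsection{General interactions}

\begin{lemma}[A square loop]\label{square}
If $\sigma$ is a flat square of $s\times s$ faces with $s\le n/8$ then
$\mathrm{cost}(\sigma)\le Cs\ell\ln(s\ell)$.
\end{lemma}

\begin{proof}
We work in microscopic units. The square $\Sigma$ has side $s\ell$ and lies
between two layers of sites. Let $x$ be at height $x_3>0$ above a point of
$\Sigma$ whose distance to the boundary of $\Sigma$ is $t>0$. Put
$\chi(x):=\max(0,1-x_3/t)$, and put $\chi:=0$ at all other sites. Let $d_x$ be
the distance from $x$ to the boundary of $\Sigma$.

The function $\chi$ jumps by $1-O(1/d_x)$ across $\Sigma$. Elsewhere its
increments between neighboring sites are $O(1/d_x)$. Therefore, for $|x-y|\le r$,
\[
\sigma_{xy}\,\e^{i\pi(\chi(y)-\chi(x))}=\e^{i\varphi_{xy}},\qquad
|\varphi_{xy}|\le\varphi_x:=\frac{C}{1+d_x}\,\mathbf{1}\{d_x\le2s\ell+r\}.
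\]
Note that $\sum_x\varphi_x^2\le Cs\ell\ln(s\ell)$.

Let $H_\pm$ be the image of $H(\sigma U,B)$ under the spin rotation
\[
a_{y,\uparrow}\mapsto\e^{\pm i\pi\chi(y)}a_{y,\uparrow},\qquad
a_{y,\downarrow}\mapsto\e^{\mp i\pi\chi(y)}a_{y,\downarrow}.
\]
By \eqref{charges}, $\fe$ and $b$ are invariant under uniform rotations of this
kind. Hence $H_\pm$ is obtained from $H(U,B)$ by multiplying $a_{y,\uparrow}$ by
$\e^{\pm i\varphi_{xy}}$, and $a_{y,\downarrow}$ by $\e^{\mp i\varphi_{xy}}$,
inside each $\fe_x$ and $b_x$. The terms of first order in $\varphi$ cancel in
$H_++H_-$, so that
\[
\big\|\tfrac12(H_++H_-)-H(U,B)\big\|\le C\sum_x\varphi_x^2 .
\]
Both $H_\pm$ are unitarily equivalent to $H(\sigma U,B)$. Convexity of
$H\mapsto\ln\Tr\e^{-\beta H}$ now gives
$\ln Z(\sigma U,B)\ge\ln Z(U,B)-Cs\ell\ln(s\ell)$. Exchanging $U$ and $\sigma U$
gives the other inequality.
\end{proof}

\begin{lemma}[Arbitrary loops]\label{dyadic}
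Let $L$ be a power of two with $2\le L\le n/8$. For every $\sigma_0$ there is
$\sigma$ with $\dd\sigma=\dd\sigma_0$ and
\[
\mathrm{cost}(\sigma)\le C\ell\ln(L\ell)\big(|\dd\sigma_0|\ln L+n^3L^{-2}\big).
\]
\end{lemma}

\begin{proof}
All chains are taken modulo $2$. Let $f_1$ be the boundary of $\sigma_0$.
Suppose that $f_s$ is a cycle made of $|f_s|$ edges of a cubic grid of mesh $s$.
Choose one of the eight subgrids of mesh $2s$, and round each vertex down to
this subgrid. This maps $f_s$ to a cycle $f_{2s}$. A given edge is collapsed to
a point for half of the subgrids, so one of them gives $|f_{2s}|\le|f_s|/2$.

Join each vertex to its image by a fixed path of at most three edges. An edge,
its image and the two joining paths bound at most $C$ squares of side $s$. The
joining paths cancel in the sum over the edges of the cycle. Thus $f_s+f_{2s}$
is the boundary of at most $C|f_s|\le C|f_1|/s$ such squares. By Lemma
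\ref{square} their total cost is at most $C|f_1|\ell\ln(L\ell)$.

After $\log_2L$ steps we reach a null--homologous cycle $f_L$. It is the
boundary of at most $3(n/L)^3$ squares of side $L$. Let $\sigma$ be the product
of all the squares used.
\end{proof}

\subsection{Narrow bands}

\begin{lemma}[Perimeter law]\label{perimeter}
If $t_r$ in Definition \ref{narrow} is small enough then, for narrow bands and
all $\sigma$,
\[
\mathrm{cost}(\sigma)\le C\ell\,|\dd\sigma|+C .
\]
\end{lemma}

\begin{proof}
Let $T_x$ and $T_x^\sigma$ be the operator $\fe_x''$ for the pairs $(U,B)$ and
$(\sigma U,B)$. The rest $H^0$ of the Hamiltonian is the same for both pairs and
commutes with all site parities. We expand both partition functions in Dyson
series around $H^0$; these converge absolutely. We group the terms according to
the set $X$ of sites $x$ whose operator occurs at least once.

A \emph{polymer} is a set of sites that is connected for the relation
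$|x-x'|\le2r$. Call a polymer $\gamma$ \emph{trivial} if there are signs
$\varsigma_y$ on $\gamma+\Lambda_r$ with $\sigma_{xy}=\varsigma_x\varsigma_y$
for $x\in\gamma$ and $|x-y|\le r$. If a component $\gamma$ of $X$ is trivial, we
may replace $T_x^\sigma$ by $T_x$ for all $x\in\gamma$ without changing the
trace. Indeed, this is achieved by conjugation with a product of site parities
in $\gamma+\Lambda_r$, which commutes with $H^0$ and with the operators of the
other components.

For each non--trivial component, write its insertion of operators $T^\sigma$ as
the insertion of operators $T$ plus the difference of the two, and expand. This
gives
\[
Z(\sigma U,B)=\sum_{\mathcal{F}}Z_{\mathcal{F}},
\]
where $\mathcal{F}$ runs over families of non--trivial polymers at mutual
distance larger than $2r$. The term $Z_{\mathcal{F}}$ collects all $X$ having
the members of $\mathcal{F}$ among their components, with the difference
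inserted on each member of $\mathcal{F}$ and operators $T$ inserted elsewhere.

Let $N$ be the total number of sites in $\mathcal{F}$, and let $H_{\mathcal{F}}$
be $H(U,B)$ without the $T_x$ with $x$ within distance $2r$ of $\mathcal{F}$. We
resum the insertions outside $\mathcal{F}$. Then $Z_{\mathcal{F}}$ is a signed
sum of $2^{|\mathcal{F}|}$ Dyson series around $H_{\mathcal{F}}$, in which
exactly the $N$ sites of $\mathcal{F}$ occur. By H\"older's inequality,
\[
|Z_{\mathcal{F}}|\le2^{|\mathcal{F}|}(\e^{t_r}-1)^N\Tr\e^{-\beta H_{\mathcal{F}}}
\le\Big(2(\e^{t_r}-1)\,\e^{t_r(4r+1)^3}\Big)^NZ(U,B).
\]
The number of polymers with $N$ sites that contain a given site is at most
$A^N$, where $A$ depends only on $r$. We fix $t_r$ so that the last bracket is
at most $(\e A)^{-1}$. Then
\[
\ln Z(\sigma U,B)-\ln Z(U,B)\le\sum_{\gamma\text{ non--trivial}}(\e A)^{-|\gamma|}.
\]

A polymer with $N$ sites lies, with its $r$--neighborhood, in a box of side
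$CN$. Suppose that this box is smaller than half the torus and meets no edge
with $\dd\sigma=-1$. Then $\sigma$ is a coboundary on the cubes that meet the
box, and the polymer is trivial. So a non--trivial polymer either has at least
$n\ell/C$ sites, or lies within distance $CN$ of one of $|\dd\sigma|$ edges of
length $\ell$. The last sum is therefore at most
\[
C\ell|\dd\sigma|\sum_{N\ge1}N^3\e^{-N}+C(n\ell)^3\e^{-n\ell/C}.
\]
Exchanging $U$ and $\sigma U$ completes the proof.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Proof of Theorem \ref{main}}

The constants $\delta,C_1,C_2,\tau$ are already fixed. We set $h_0:=1/(8C_2)$.
We shall choose $\lambda$ and $q$ large, then $\theta$ small, and finally $\ell$
large. Fix $S\in\mathcal{S}$ and $Y\ge\tau|G|$, and consider
\[
\mathcal{A}:=\mathcal{A}(S)\cap\{\E(\hat S)\ge Y\}.
\]

\emph{Step 1: the gain.} On $\mathcal{A}$, Lemma \ref{removal} and (b) give
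\[
\sum_u(\E_u-\E_u')\ge\tfrac78\E(\hat S)-Cq^{-2}|G|,\qquad
\langle B\rangle_D+\langle B'\rangle_D\le C\big(|G|+\E(\hat S)\big).
\]
By (c) and \eqref{fluxbound}, $M_h(B')=M_0(B')$ and
$|M_h(B)-M_0(B)|\le\E(\hat S)/8$. Recall also that $|G|\le\E(\hat S)/\tau$. For
large $\lambda$ and $q$, Proposition \ref{comparison} thus yields
\begin{equation}\label{gain}
\e^{-\beta\ell^3M_h(B)}\Tr\e^{-\beta(H(U,B)+K_z)}
\le\e^{-\beta\ell^3\E(\hat S)/2}\;\e^{-\beta\ell^3M_h(B')}Z(U',B').
\end{equation}

\emph{Step 2: the return to a magnetic field.} By (c), the closed cochain
$\nu^S$ has even flux through the three cross--sections. So $(-1)^{\nu^S}$ is a
coboundary, and it equals $-1$ on at most $3|G|$ plaquettes. We claim that it
can be written as $\dd\sigma$, with $\sigma$ depending only on $\nu^S$ and
\begin{equation}\label{sigmacost}
\mathrm{cost}(\sigma)\le\tfrac18\beta\ell^3\tau|G|+\Upsilon .
\end{equation}
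For narrow bands this is Lemma \ref{perimeter}, with $\Upsilon:=C$. In general,
apply Lemma \ref{dyadic} with $L$ the largest power of two not exceeding
$\min(n/8,\e^{\eta_1\ell})$. For large $\ell$, the first term in that lemma is
at most $C\eta_1^2\ell^3|G|$. So \eqref{sigmacost} holds for a small constant
$\eta_1>0$, with
\[
\Upsilon:=C\ell^2n^3\max\big(n^{-2},\e^{-2\eta_1\ell}\big).
\]

\emph{Step 3: integration over the field.} We split $\mathcal{A}$ according to
the value of $(V^S,\nu^S)$. For a fixed value, the map
$(U,B)\mapsto(\sigma U',B')$ is a translation in the group $\mathfrak{F}$, by
\eqref{surgery} and \eqref{illegal}. It preserves $\mu$, and hence
\[
\int\e^{-\beta\ell^3M_h(B')}Z(U',B')\,\dd\mu
\le\e^{\mathrm{cost}(\sigma)}\mathcal{Z}_h .
\]
There are at most $\e^{C_q|G|}$ values of $V^S$. To sum over $\nu^S$ we use that,
on $\mathcal{A}$,
\[
\tfrac12\E(\hat S)\ge\tfrac14Y+\frac{\pi}{4C_2}\sum_p|\nu_p^S| .
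\]
By \eqref{gain} and \eqref{sigmacost}, the bracket in Lemma \ref{holder} is
therefore at most $\exp(-\beta\ell^3Y/8+\Upsilon+C_q|G|)$. Since $|G|\le Y/\tau$,
we can choose $\theta$ so small that $C_\lambda\theta^2\ell^3|G|$ is at most
$\theta\beta\ell^3Y/32$. For large $\ell$ that lemma then gives
\begin{equation}\label{peierls}
\PP_h(\mathcal{A})\le\exp\big(-\theta\beta\ell^3Y/16+\Upsilon\big).
\end{equation}

\emph{Step 4: the sum over contours.} Let $y>0$. We may assume that
$y\ge2\pi/n^2$, the smallest positive value of $|\bar B|$. If $|\bar B|\ge y$
then, by Lemma \ref{contour} and \eqref{fluxbound}, some $\mathcal{A}(S)$ occurs
with
\[
\E(\hat S)\ge Y:=\max\big(\tau|G|,\,n^3y/C_2\big).
\]
We use half of the exponent in \eqref{peierls} to sum over $S\in\mathcal{S}$.
For large $\ell$ this gives
\[
\PP_h(|\bar B|\ge y)\le
\exp\Big(-\frac{\theta\beta}{32C_2}\,\ell^3n^3y+\Upsilon\Big).
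\]
For narrow bands, $\Upsilon\le Cn^3y$. In general, $\Upsilon\le C\ell^2n^3y$ as
soon as $y\ge\e^{-2\eta_1\ell}$. So \eqref{mainbound} holds for large $\ell$
with $\eta:=\min(2\eta_1,\theta\beta/(64C_2))$. \qed

\subsection{Proof of Corollary \ref{perfect}}

Apply \eqref{mainbound} with $y=2\pi/n^2$. Conditioned on $\bar B=0$, the state
$\omega_h$ does not depend on $h$. This proves (i). For the same reason,
\[
\mathcal{Z}_h\,\PP_h(\bar B=0)=\mathcal{Z}_0\,\PP_0(\bar B=0),
\]
so $p_n(h)-p_n(0)\to0$ for narrow bands and $|h|\le h_0$.

To treat large $h$, decompose $B=B^0+B^\perp$ orthogonally, where $B^\perp$ is a
coboundary and $B^0$ equals $2\pi N_i/n^2$ on the plaquettes normal to the
$i$--th axis. The image of $\mu$ is a multiple of the counting measure for
$(N_1,N_2,N_3)$ times Lebesgue measure for $B^\perp$. Moreover,
\begin{equation}\label{split}
M_h(B)=\frac{\|B^0\|^2}{2\kappa}-hn^3\bar B+\frac{\|B^\perp\|^2}{2\kappa}.
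\end{equation}
Since $|\ln Z(U,B)|\le C\ell^3n^3$, we get
$\liminf_n(p_n(h)-p_n(0))\ge\kappa h^2/2-C$. This proves (ii). \qed

\subsection{Proof of Theorem \ref{normal}}

We use Lemma \ref{substitution} (i), which does not need Hypothesis \ref{SC},
with $D=\T$. From $(\psi_j-w_{jk}\psi_k)^*(\psi_j-w_{jk}\psi_k)\ge0$ we get
\[
\mathcal{K}_\T(\psi)\le\sum_jv_jg_j\psi_j^*\psi_j .
\]
After this replacement the boxes decouple, and by (F2) the pressure of each box
is close to $-\min\ff=P(0)$. For a lower bound, take the product of the Gibbs
states of the $H_j$ as a trial state. In it each $\psi_j$ has mean zero, so
$\mathcal{K}_\T(\psi)$ has non--negative mean. Thus, for any $\varepsilon>0$ and
large $\ell$,
\[
\big|(\beta\ell^3)^{-1}\ln Z(U,B)-n^3P(0)\big|\le\varepsilon\big(n^3+\|B\|^2\big)
\]
for all magnetic fields.

Now use \eqref{split}. The Gaussian integrals over $B^\perp$, with
$1/(2\kappa)$ replaced by $1/(2\kappa)\pm\varepsilon$, differ by a factor at
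most $C^{n^3}$. The function $\|B^0\|^2/(2\kappa)-hn^3\bar B$ is $n^3$ times a
strictly convex quadratic function of $B^0\in\mathbb{R}^3$, with minimum at
$(0,0,\kappa h)$. It is sampled on a lattice of mesh $2\pi/n^2$. For
$\varepsilon$ small and $n,\ell$ large, the relative weight of
$\{|\bar B-\kappa h|\ge y\}$ is therefore at most
$\exp(-\beta\ell^3n^3y^2/(4\kappa))$. \qed

\section{Appendix: Proof of Proposition \ref{generic}}

Completing the square in the definition of $\ff$ gives
\begin{equation}\label{infconv}
\ff(c)=\min_{\rho\in E_1}\big\{f(\rho)-g|\rho(b)|^2+g|c-\rho(b)|^2\big\}.
\end{equation}
Hence $-\min\ff=\Pi(g):=\max_\rho\{g|\rho(b)|^2-f(\rho)\}$, which is convex and
non--decreasing in $g$, with $\Pi(0)=-\ff(0)$. Let
$g_{\mathrm c}:=\sup\{g\ge0:\Pi(g)=\Pi(0)\}$. It is finite if some
$\rho(b)\ne0$, and $0$ minimizes $\ff$ for $g\le g_{\mathrm c}$.

The derivative of a convex function is differentiable almost everywhere. So for
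almost every $g>g_{\mathrm c}$ there are $m>0$ and $A<\infty$ with
\[
\Pi(g+s)\le\Pi(g)+sm^2+As^2\qquad\text{for small }|s|.
\]
For every $\rho\in E_1$ it follows that
\[
f(\rho)-g|\rho(b)|^2+\Pi(g)\ge s\big(|\rho(b)|^2-m^2\big)-As^2 .
\]
Take for $s$ a small fixed multiple of the bounded quantity $|\rho(b)|^2-m^2$.
The right--hand side is then at least $c_1(|\rho(b)|-m)^2$ for some $c_1>0$.
Inserting this into \eqref{infconv} gives Hypothesis \ref{SC} with
$c_0=\frac12\min(c_1,g)$. \qed

\end{document}
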